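\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Large deviation principle for H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the large deviation principle for empirical distributions of Benedicks--Carleson H\'enon maps. The reference measure is area on any compact subset of the trapping region that has nonempty interior and avoids one stable separatrix. The rate function is the lower semi-continuous regularization of the Lyapunov exponent minus the entropy. This is a special case of a theorem on topologically mixing attractors of mildly dissipative $C^\infty$ diffeomorphisms of the disc, which assumes nothing about critical orbits, positivity of exponents or SRB measures.
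\end{abstract}

\maketitle

\section{Introduction}

Let $f_{a,b}(x,y)=(1-ax^2+y,bx)$ be the H\'enon map. For every small $b>0$, Benedicks \& Carleson \cite{BC} found a positive measure set of $a$ near $2$ for which $f_{a,b}$ has a non-hyperbolic attractor. For almost every point $x$ of its basin, the empirical distributions
$$\delta_x^n=\frac1n\sum_{i=0}^{n-1}\delta_{f^ix}$$
converge to an SRB measure \cite{BV,BY}. In this paper we determine the exponential rate, in terms of area, of deviations of any size from this limit.

Our setting is the following. Let $f$ be a $C^\infty$ diffeomorphism of $\mathbb R^2$, and let $D$ be a closed disc with piecewise smooth boundary such that $fD\subset\inte D$ and $|\det Df|<1$ on $D$. Put $\Lambda=\bigcap_{n\ge0}f^nD$. We assume:
\begin{itemize}
\item[(A1)] $\Lambda$ is not a point, and $f$ is topologically mixing on $\Lambda$;
\item[(A2)] no periodic orbit attracts a nonempty open subset of $D$;
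\item[(A3)] for every ergodic measure on $\Lambda$ and almost every $x$, both branches of the stable manifold $W^s(x)$ leave $D$.
\end{itemize}
By (A2) there is no sink. Hence every ergodic measure has exactly one negative Lyapunov exponent, and $W^s(x)$ is the corresponding Pesin curve. Condition (A3) is the \emph{mild dissipation} of Crovisier \& Pujals, who established it for H\'enon maps with $1<a<2$ and $0<|b|<1/4$ \cite[Theorem 2]{CP}.

Let $\mathcal M$ be the space of Borel probability measures on $D$ with the Kantorovich metric $d$, which induces the weak topology. Let $\mathcal M_f$ be the set of invariant ones. For $\mu\in\mathcal M_f$ let $h(\mu)$ be the entropy and $\lambda(\mu)=\lim_n\frac1n\int\log\|Df^n\|\,d\mu$ the top Lyapunov exponent. Define
$$F(\mu)=\begin{cases}h(\mu)-\lambda(\mu)&\text{if }\mu\in\mathcal M_f,\\-\infty&\text{otherwise,}\end{cases}
\qquad I(\mu)=-\lim_{\varepsilon\to0}\ \sup_{d(\nu,\mu)\le\varepsilon}F(\nu).$$
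Ruelle's inequality gives $F\le0$. The function $I$ is lower semi-continuous, and it is convex because $F$ is affine on $\mathcal M_f$. Write $\Leb$ for area, and put
$$A_n(\mu,\varepsilon)=\{x\in D\colon d(\delta_x^n,\mu)\le\varepsilon\}.$$

Choose a fixed point $p\in D$. It is topologically a saddle (Lemma \ref{saddle}). A \emph{cut} is an arc of a stable manifold which has its endpoints on $\partial D$ and otherwise lies in $\inte D$. A \emph{cell} is a Jordan domain with closure in $\inte D$, bounded by finitely many arcs taken alternately from $W^u(p)$ and from cuts in $W^s(p)$ that do not meet the domain. Let $\mathcal U$ be the set of points of $D$ whose forward orbit enters a cell. It is open in $D$, and we show in Sect.\ref{cells} that it contains every point whose $\omega$-limit set is $\Lambda$.

\begin{theorema}
Let $f$ satisfy {\rm (A1)--(A3)}, and let $B\subset\mathcal U$ be a compact set whose interior meets $\Lambda$ or $W^s(p)$. Then area on $B$ satisfies the large deviation principle with rate function $I$. That is, for every open $\mathcal G\subset\mathcal M$ and every closed $\mathcal K\subset\mathcal M$,
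\begin{align}
\varliminf_{n\to\infty}\frac1n\log\Leb\{x\in B\colon\delta_x^n\in\mathcal G\}&\ge-\inf_{\mathcal G}I,\label{low}\\
\varlimsup_{n\to\infty}\frac1n\log\Leb\{x\in B\colon\delta_x^n\in\mathcal K\}&\le-\inf_{\mathcal K}I.\label{up}
\end{align}
On the whole of $D$, for every $\mu\in\mathcal M$ with $\mu(\mathcal U)=1$,
\begin{equation}\label{local}
\lim_{\varepsilon\to0}\varliminf_{n\to\infty}\frac1n\log\Leb A_n(\mu,\varepsilon)
=\lim_{\varepsilon\to0}\varlimsup_{n\to\infty}\frac1n\log\Leb A_n(\mu,\varepsilon)=-I(\mu).
\end{equation}
\end{theorema}

For the maps of Benedicks \& Carleson, $\mathcal U$ omits at most one arc. Take for $p$ the fixed point in the first quadrant.

\begin{theoremb}
Let $(a,b)$, $b>0$, be a Benedicks--Carleson parameter. Then $f_{a,b}$ satisfies {\rm (A1)--(A3)} on a rectangle $D$, and $\mathcal U\supset D\setminus W^+$, where $W^+$ is the arc of $W^s(p)$ from $p$ to the upper side of $D$. The large deviation principle \eqref{low}, \eqref{up} holds for every compact set $B\subset D\setminus W^+$ with nonempty interior, and \eqref{local} holds for every $\mu$ without an atom at $p$.
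\end{theoremb}

The contraction principle, the convexity of $I$ and Varadhan's lemma \cite{DZ} give the following. For a continuous $\varphi\colon D\to\mathbb R$ write $S_n\varphi=\sum_{i<n}\varphi\circ f^i$ and $\mu(\varphi)=\int\varphi\,d\mu$.

\begin{cor}
Let $B$ be as in Theorem A or B, and let $\varphi$ be continuous. If $\alpha<\mu(\varphi)<\beta$ for some $\mu\in\mathcal M_f$, then
$$\lim_{n\to\infty}\frac1n\log\Leb\Bigl\{x\in B\colon\alpha\le\frac1nS_n\varphi(x)\le\beta\Bigr\}=\sup\{F(\mu)\colon\alpha<\mu(\varphi)<\beta\}.$$
Moreover,
$$\lim_{n\to\infty}\frac1n\log\int_Be^{S_n\varphi}\,d\Leb=\sup_{\mu\in\mathcal M_f}\{h(\mu)-\lambda(\mu)+\mu(\varphi)\}.$$
\end{cor}

For uniformly hyperbolic systems such results are classical \cite{Ki,OP,Yo}. Chung \& Takahasi \cite{CT} proved the principle for Lebesgue measure and Benedicks--Carleson quadratic maps, with a rate function of the above form. Chung, Rivera-Letelier \& Takahasi \cite{CRT} then removed all conditions on critical orbits, treating every topologically exact smooth interval map with non-flat critical points. Takahasi \& Tsujii \cite{TT} covered all $S$-unimodal maps with a non-flat critical point, and found a bimodal map for which the principle fails. Theorem B is a two-dimensional counterpart of the principle in \cite{CT}, and Theorem A is a counterpart of \cite{CRT}.

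For H\'enon attractors, the results known to us are those of Melbourne \& Nicol \cite{MN} and Rey-Bellet \& Young \cite{RY}. They concern H\"older functions and deviations close to the mean, with the SRB measure as reference, and they do not express the rate through entropy and exponents.

We do not treat the SRB measure as a reference measure. Nor do we know whether \eqref{up} holds for $B=D$ in Theorem B. Orbits starting near $W^+$ can overshoot the outermost fold of the attractor, and our method does not compare them with orbits of the attractor.

The overall plan comes from \cite{CT,CRT}: a subexponential fraction of each dynamically small piece is brought back to a fixed scale after a short delay, and these returns are iterated to build an invariant measure. In dimension two there is no Koebe principle, and tangencies prevent us from comparing different unstable curves by stable holonomy. We replace these tools by three statements.
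\begin{itemize}
\item A connected set whose iterates never reach far across one fixed cut is small most of the time (Proposition \ref{thin}).
\item Up to a subexponential factor, the area of a deviation set is at most the length of a slightly larger deviation set on \emph{any} path that reaches across this cut (Lemma \ref{area}). No transversality is required.
\item Such paths can be renewed with control of their derivatives, at a small exponential cost (Proposition \ref{return}).
\end{itemize}

Several ideas are borrowed. Cutting the disc along stable manifolds and following chains of unstable branches come from \cite{CP,CPT}; see \cite{BS,CP26} for related results. Domains bounded by invariant curves are combined with transitivity in \cite{BCS,RRTU}, and the argument with two loops in Sect.\ref{branches} is Oliveira's \cite{Ol}. Lemma \ref{markov} and the count of near-critical values in Proposition \ref{return} follow Yomdin \cite{Y83,Y87}. His methods were applied to related problems on surfaces in \cite{Bu,BCS}.

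There are five more sections. Sect.2 contains the topological arguments, and Sect.3 constructs the returns. Sect.4 and Sect.5 give the upper and lower estimates of Theorem A. Theorem B is proved in Sect.6.

\section{Topology of the attractor}

In this section we show that small connected sets in $\Lambda$ typically grow, and derive the two geometric facts used later, Proposition \ref{thin} and Lemma \ref{cross}.

Until Sect.6 we assume (A1)--(A3). We rescale so that $\diam D\le1$, and fix a Lipschitz constant $L\ge2$ for $f$ and $f^{-1}$ on a neighborhood of $D$. A \emph{continuum} is a nonempty compact connected set. The set $\Lambda$ is a continuum of zero area. A \emph{path} is a continuous map defined on $[0,1]$, which we identify with its image when convenient.

\subsection{Cuts and saddles}
A cut divides $D$ into two \emph{sides}. A set \emph{straddles} the cut if it meets both sides. By (A3), almost every point $x$ of any ergodic measure lies on a cut $W(x)\subset W^s(x)$, and $\diam f^nW(x)\to0$. This includes all periodic points.

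\begin{lemma}\label{saddle}
Let $q\in D$ be fixed by an iterate $g$ of $f$. There are continuous coordinates near $q$ in which $g(x,y)=(\pm2x,\pm y/2)$.
\end{lemma}
\begin{proof}
One eigenvalue lies in $(-1,1)$ and the other does not. In the hyperbolic case apply the Hartman--Grobman theorem. Otherwise the reduction principle \cite{PT} conjugates $g$ locally to $(\phi(x),\pm y/2)$, where $\phi$ is the map on a center manifold.

Suppose $\phi^2$ has a fixed point $c\ne0$ near $0$, say $c>0$. Then $[0,c]\times\{0\}$ is invariant under $g^2$, so it lies in $\Lambda$. A thin box over $(0,c)$ is then a small open set that meets $\Lambda$ and is mapped into itself by $g^2$, contrary to (A1). By (A2), $0$ does not attract on either side. So $0$ is topologically repelling, and $\phi$ is conjugate to $\pm2x$.
\end{proof}

We take the chart to be $[-2,2]^2$, contained in $\inte D$ and meeting $W(q)$ only in the $y$-axis. The lemma shows that $g$ has finitely many fixed points in $D$. The $x$-axis generates a curve $W^u(q)\subset\Lambda$, whose two \emph{unstable branches} start on different sides of $W(q)$. In particular $\Lambda$ straddles $W(q)$. By (A1), so does a high iterate of any small open disc meeting $\Lambda$. Therefore
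\begin{equation}\label{sdense}
\text{every open set that meets $\Lambda$ meets $W^s(q)$.}
\end{equation}

A compact arc of $W^u(q)$ has the form $g^k([s,t]\times\{0\})$. We call $g^k([s,t]\times[-\eta,\eta])$ a \emph{tube} around it. A path \emph{runs through} the tube if some subpath lies in the tube and joins its two ends.

\begin{lemma}\label{incl}
Let $q$ be fixed by an iterate $g$ of $f$.
\begin{itemize}
\item[(a)] Suppose a continuum $C\subset\inte D$ meets a cut in $W^s(q)$ and is not contained in it. Then $q$ has an unstable branch $\Gamma$ with $\dist(z,g^{2n}C)\to0$ for all $z\in\Gamma$.
\item[(b)] Given $\tau>0$ and a tube around an arc of $W^u(q)$, the following holds for all large $n$. If a path $\gamma$ in $fD$ has points at distance at least $\tau$ from $W(q)$ on both sides, then $g^n\gamma$ runs through the tube.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $W'$ be the cut. Choose an even $k$ such that $g^kW'$ lies in the $y$-axis of the chart. Every neighborhood of $C\cap W'$ contains a subcontinuum $C'$ of $C$ that meets $W'$ and is not contained in it. The set $C\cap W'$ avoids the endpoints of $W'$. So if the neighborhood is small, $g^kC'$ lies in the chart, meets the $y$-axis and is not contained in it. Its projection to the $x$-axis contains a nondegenerate interval ending at $0$. Now iterate the linear map.

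(b) Take a compact subarc of $W(q)\cap\inte D$ whose interior contains $W(q)\cap fD$. Thicken it to a strip, using a preimage of the chart. If the strip is thin, it lies in $\inte D$ within distance $\tau/2$ of $W(q)$, its short edges miss $fD$, and its long edges are on different sides of $W(q)$. Hence $\gamma$ has a subpath in the strip joining the long edges. Map this subpath into the chart and iterate the linear map.
\end{proof}

\subsection{Density of unstable branches}\label{branches}

\begin{prop}\label{dense}
Every unstable branch of every periodic point is dense in $\Lambda$. Every nondegenerate subcontinuum of $\Lambda$ that is invariant under an iterate of $f$ equals $\Lambda$.
\end{prop}
\begin{proof}
\emph{Step 1. Let $g$ be an orientation preserving iterate of $f$, and $C=gC\subset\Lambda$ a nondegenerate continuum. Then $C$ contains an unstable branch of a fixed point of $g$.}

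A bounded component of $\mathbb R^2\setminus C$ would lie in every disc $f^nD$, whereas $\Leb\Lambda=0$. So $C$ does not separate the plane. By the Cartwright--Littlewood theorem \cite{CL}, it contains a fixed point $q$ of $g$. Since $\diam g^nW(q)\to0$, we have $C\not\subset W(q)$, and Lemma \ref{incl}(a) applies.

Thus the second assertion follows from the first. From now on $\Gamma$ is an unstable branch of a periodic point $q$, and $g$ is an orientation preserving iterate fixing all four branches of $q$.

\smallskip
\emph{Step 2. Suppose a Jordan domain $\Omega\subset D$ meets $\Lambda$, and $\partial\Omega$ lies in the union of $\Gamma$ and finitely many cuts through periodic points. Then $\Gamma$ is dense.}

Take $x\in\Omega\cap\Lambda$ whose forward $g$-orbit is dense in $\Lambda$. Since $\Leb g^n\Omega\to0$, we have $\dist(g^nx,g^n\partial\Omega)\to0$. The images of the cuts converge to periodic orbits. So $\Lambda\setminus\overline\Gamma$ is finite. It is also open in the continuum $\Lambda$, hence empty.

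\smallskip
\emph{Step 3. If $\Gamma$ meets $W^s(q)$, then $\Gamma$ is dense.}

By invariance $\Gamma$ meets $W(q)$. Let $z$ be its first point there. The arcs from $q$ to $z$ in $\Gamma$ and in $W(q)$ bound a Jordan domain $\Omega$ on one side of $W(q)$. The point $gz$ is interior to the stable arc, and $g$ preserves the two sides locally along $W(q)$. Hence the points of $\Gamma$ just before $gz$ lie in $\Omega$, and Step 2 applies.

\smallskip
Let $\omega(\Gamma)$ be the intersection of the closures of the tails of $\Gamma$. It is a $g$-invariant continuum.

\smallskip
\emph{Step 4. If $\Gamma\subset\omega(\Gamma)$, then $\Gamma$ is dense.}

By Step 3 we may suppose $\Gamma\cap W^s(q)=\emptyset$. Let $\Gamma$ start along the positive $x$-axis. Its tails accumulate on $(1/2,0)$, say from above. So the interior of
$$\Delta=\{0<x\le1,\ 0<y\le1,\ xy\le1/8\}$$
meets $\Gamma$. By \eqref{sdense} it also meets a stable branch $S$ of $q$. After their initial segments, $\Gamma$ and $S$ avoid $\overline\Delta\setminus\Delta$. So they have first points $z_1$ and $z_2$ in $\Delta$, counting from $q$. Since $g^{-1}z_1\notin\Delta$ and $gz_2\notin\Delta$, we have $y(z_1)>1/2$ and $x(z_2)>1/2$. Thus $z_1$ is above the diagonal and $z_2$ is below it.

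Close up the arc of $\Gamma$ from $q$ to $z_1$ by the straight segment $[z_1,q]\subset\Delta\cup\{q\}$. Do the same for $S$ and $z_2$. The two Jordan curves meet only at $q$. They cross there, because the direction of $z_2$ lies in the sector between the positive $x$-axis and the direction of $z_1$, while the $y$-axis does not. This contradicts the Jordan curve theorem.

\smallskip
\emph{Step 5. If $\Gamma$ is not dense, it straddles $W(q')$ for some periodic point $q'$.}

Let $\mathcal B$ be the finite set of $g$-invariant unstable branches contained in $\overline\Gamma$, and let $\Gamma_1\in\mathcal B$. If $\omega(\Gamma_1)$ were a point, $\Gamma_1\subset\Lambda$ would contain a stable branch of that point, contrary to (A3). By Step 1, $\omega(\Gamma_1)$ contains an unstable branch $\Gamma_2$ of a fixed point $q'$ of $g$.

If $g\Gamma_2\ne\Gamma_2$, then $\overline\Gamma\supset W^u(q')$ and we are done. Otherwise $\Gamma_2\in\mathcal B$ and $\omega(\Gamma_2)\subset\omega(\Gamma_1)$, and we repeat the argument with $\Gamma_2$. If this never stops, some branch in $\mathcal B$ is contained in its own limit set. By Step 4 that branch is dense, and hence so is $\Gamma$, a contradiction.

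\smallskip
\emph{Step 6.} Suppose $\Gamma$ is not dense, and take $q'$ from Step 5. By Lemma \ref{incl}(b), $\overline\Gamma\supset W^u(q')$. So an unstable branch of $q'$ is not dense, and it straddles some $W(q'')$. By Step 3, $q''\ne q'$, so the two cuts are disjoint.

Choose an arc of $W^u(q')$ whose endpoints are separated by each of the two cuts, and a thin tube around it. By Lemma \ref{incl}(b), infinitely many disjoint subarcs of $\Gamma$ run through this tube. Hence $\Gamma$ contains three disjoint arcs joining $W(q')$ to $W(q'')$ within the region between these cuts. The outer two, together with the cuts, bound a Jordan domain containing the interior of the middle one. By Step 2, $\Gamma$ is dense after all.
\end{proof}

\subsection{Wide paths and thin continua}
Put $W=W(p)$ and label its sides $\pm$. Let $d_\pm(x)=\dist(x,W)$ on the side $\pm$, and $d_\pm=0$ elsewhere. For a continuum $C\subset D$ define
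$$w(C)=\min\Bigl\{\max_Cd_+,\ \max_Cd_-\Bigr\},\qquad\text{and put}\quad\rho=w(\Lambda)/2>0.$$
The function $w$ is monotone, continuous in the Hausdorff metric, and at most the diameter. We use three terms:
\begin{itemize}
\item a path $\gamma$ is \emph{wide} if it lies in $fD$ and $w(\gamma)\ge\rho$;
\item a continuum $C\subset D$ is \emph{$n$-thin} if $w(f^kC)\le\rho$ for $1\le k\le n$;
\item a continuum $C\subset D$ \emph{spreads} if it fails to be $n$-thin for some $n$.
\end{itemize}
Lemma \ref{incl}(a) and Proposition \ref{dense} give the following.
\begin{equation}\label{spread}
\begin{minipage}{0.82\textwidth}
A continuum in $\inte D$ spreads if it meets a cut in the stable manifold of a periodic point and is not contained in that cut.
\end{minipage}
\end{equation}

\begin{lemma}\label{double}
There are $N_0\ge1$ and $d_0>0$ such that, for every wide path $\gamma$ and every $n\ge N_0$, the path $f^n\gamma$ has two subpaths with $w>\rho$ at distance at least $d_0$ from each other.
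\end{lemma}
\begin{proof}
By Proposition \ref{dense}, each unstable branch of $p$ contains an arc whose endpoints are on different sides of $W$, at distance more than $\rho$ from it. Apply Lemma \ref{incl}(b) to thin disjoint tubes around these two arcs.
\end{proof}

\begin{lemma}\label{typical}
Let $\mu$ be ergodic. For $\mu$-a.e.\ $x$, the set $\Lambda$ straddles $W(x)$, and every nondegenerate subcontinuum of $\Lambda$ containing $x$ spreads.
\end{lemma}
\begin{proof}
The map $f$ sends the component of $W(x)\cap\Lambda$ containing $x$ onto the corresponding component for $fx$. So its diameter tends to $0$ along the orbit. By Poincar\'e recurrence, this component is $\{x\}$ for a.e.\ $x$. If $\mu$ is periodic, \eqref{spread} finishes the proof.

Let $\mu$ be non-atomic. Compact stable arcs are null sets, since their iterates have constant measure and vanishing diameter. Up to a null set, $\Lambda$ is covered by countably many compact sets $P$ on which local stable manifolds vary $C^1$-continuously. We take each $P$ so small that it lies in the interior of a rectangle in $\inte D$ which these manifolds cross from top to bottom as graphs. Two such \emph{plaques} are equal or disjoint, and $\mu|_P$ induces a non-atomic measure on the ordered set of plaques. So for a.e.\ $x\in P$, every one-sided neighborhood of the plaque of $x$ has positive measure. In particular $\Lambda$ straddles $W(x)$.

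Let $C\subset\Lambda$ be a nondegenerate continuum containing such a point $x$. A small nondegenerate subcontinuum through $x$ stays in the rectangle and is not contained in the plaque of $x$. Hence $C$ meets $W^s(y)$ for all $y$ in a set $P'$ with $\mu(P')>0$.

Choose $y_1,y_2,\ldots$ independently according to the normalization of $\mu|_{P'}$. Almost surely they are dense in the support of $\mu|_{P'}$, and each $(y_1,\ldots,y_j)$ is recurrent for $f\times\cdots\times f$. So there are $n_j\to\infty$ with $f^{n_j}y_i\to y_i$ for every $i$. We may assume that $f^{n_j}C$ converges to a continuum $K\subset\Lambda$. It contains all the $y_i$, so $\mu(K)>0$.

Choose $k\ge1$ with $\mu(K\cap f^kK)>0$. The closure of $\bigcup_{i\in\mathbb Z}f^{ki}K$ is a nondegenerate $f^k$-invariant continuum. By Proposition \ref{dense} it is $\Lambda$, which straddles $W$. Since $\mu(W)=0$, consecutive sets $f^{ki}K$ share points outside $W$. Therefore one of them straddles $W$. So does $f^{ki+n_j}C$ for large $j$, and $C$ spreads by \eqref{spread}.
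\end{proof}

\begin{prop}\label{thin}
As $n\to\infty$, $\frac1n\sum_{k=0}^n\diam f^kC\to0$ uniformly over all $n$-thin continua $C\subset D$.
\end{prop}
\begin{proof}
The pairs $(C,x)$, where $C\subset D$ is a continuum and $x\in C$, form a compact space on which $f$ acts continuously. Suppose the statement fails, and take a limit of the empirical distributions of counterexamples in this space. It is an invariant measure with $\int\diam C>0$, for which almost every $C$ satisfies $w(C)\le\rho$. By invariance, almost every $C$ lies in $\Lambda$ and does not spread. Some ergodic component has the same properties. Its projection to the coordinate $x$ contradicts Lemma \ref{typical}.
\end{proof}

\subsection{Crossing property of cells}\label{cells}
An unstable branch of $p$ is dense, so it meets $W$. The domain in Step 3 of the proof of Proposition \ref{dense} is then a cell that meets $\Lambda$. Hence $\mathcal U$ contains every point whose $\omega$-limit set is $\Lambda$.

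\begin{lemma}\label{cross}
Let $B'$ be a compact subset of a cell. There is $N$ such that, for every wide path $\gamma$, the path $f^N\gamma$ meets every $N$-thin path that joins $B'$ to $\partial D$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the cell and $S$ the union of its stable edges. Let $V\subset\inte D$ be a compact neighborhood of $\overline\Omega$. By \eqref{spread}, every continuum in $V$ that meets $B'$ and $S$ spreads. By compactness in the Hausdorff metric, there is $\eta>0$ such that, for all large $N$, no $N$-thin continuum in $V$ meets both $B'$ and the $\eta$-neighborhood $S_\eta$ of $S$.

Around each unstable edge of $\Omega$ take a thin tube in $\inte V\setminus B'$ with ends in $S_\eta$. By Lemma \ref{incl}(b), $f^N\gamma$ runs through all these tubes once $N$ is large, independently of $\gamma$. In $\partial\Omega$, replace each unstable edge by the corresponding subpath of $f^N\gamma$, completed by arcs in the ends of the tube. We get a loop in $f^N\gamma\cup S_\eta$ that is homotopic to $\partial\Omega$ in $\inte V\setminus B'$. Its winding number is nonzero on $B'$ and zero on $\partial V$.

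Follow an $N$-thin path from $B'$ until it first reaches $\partial V$. This subpath meets the loop and avoids $S_\eta$, so it meets $f^N\gamma$.
\end{proof}

\section{Construction of a family of standard paths}

In this section we construct a family of wide paths that reproduces itself under an iterate of $f$. From now on all paths are $C^\infty$. For an interval $J\subset[0,1]$, let $\gamma_J$ be the restriction of $\gamma$ to $J$, reparametrized affinely by $[0,1]$. The letter $C$ now denotes constants that may depend on $\varepsilon$, $\kappa$ and $B$, but not on $n$, on the paths or on the measures.

We will often use the convexity of balls in $\mathcal M$ and the bounds
$$d(\delta_x^n,\delta_y^n)\le\frac1n\sum_{k<n}|f^kx-f^ky|,\qquad d(\delta_x^n,\delta_{f^kx}^n)\le\frac kn,\qquad d(\delta_x^n,\delta_x^{n+k})\le\frac kn.$$

\subsection{Derivatives along thin paths}

\begin{lemma}\label{markov}
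For every $\kappa>0$ and every sufficiently large integer $r$, there is $\delta\in(0,1)$ such that the quantity
$$\|\gamma\|=\max\bigl\{1,\ (\delta^{-1}\sup|\gamma^{(r)}|)^{1/r}\bigr\}$$
has the following properties for paths $\gamma$ in $D$:
\begin{itemize}
\item[(a)] $\sup|\gamma^{(j)}|\le C\|\gamma\|^j$ for $1\le j\le r$, $\ \|f^{\pm1}\gamma\|\le C\|\gamma\|$, and $\|\gamma_J\|\le\max\{1,|J|\,\|\gamma\|\}$;
\item[(b)] if $n$ is large and $\gamma$ is $n$-thin, then $e^{-\kappa n}\le\|f^n\gamma\|/\|\gamma\|\le e^{\kappa n}$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $r\ge2$ with $(2L)^{1/r}\le e^{\kappa/2}$. The Landau--Kolmogorov inequality on intervals of length $1/\|\gamma\|$ gives
$$\sup|\gamma^{(j)}|\le C_r(\diam\gamma+\delta)\|\gamma\|^j\qquad(1\le j\le r),$$
with $C_r$ independent of $\delta$. In the formula for $(f^{\pm1}\gamma)^{(r)}$, every term other than $Df^{\pm1}\cdot\gamma^{(r)}$ contains at least two derivatives of $\gamma$, whose orders add up to $r$. Hence
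$$\sup|(f^{\pm1}\gamma)^{(r)}|\le\bigl(L\delta+C_r'(\diam\gamma+\delta)^2\bigr)\|\gamma\|^r.$$
Fix $\delta$ with $4C_r'\delta\le L$. Then (a) follows, and $\|f^{\pm1}\gamma\|\le e^{\kappa/2}\|\gamma\|$ whenever $\diam\gamma\le\delta$. By Proposition \ref{thin}, an $n$-thin path has $\diam f^k\gamma\le\delta$ for all but $o(n)$ of the times $k\le n$. This proves (b).
\end{proof}

\subsection{Quick returns}\label{quick}
Fix $\varepsilon\in(0,1)$. Put $\Theta=N_0\log_2L$ and $\kappa=\varepsilon/(50\Theta)$, and apply Lemma \ref{markov} with some $r\ge4\Theta+1$. For large $n$ define
$$Q=e^{\kappa n},\qquad m=\lceil8\log_2Q\rceil,\qquad M=mN_0,\qquad q=n+M+2N_0.$$
Then $L^M\le CQ^{8\Theta}$ and $n\le q\le(1+\varepsilon/2)n$. Call a path $\gamma$ \emph{standard} if it is wide and injective, and
$$\|\gamma\|\le Q,\qquad|\gamma'|\ge e^{-\varepsilon n}.$$
Any fixed smoothly embedded wide path is standard once $n$ is large. For a compact set $A\subset D$ define
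$$\ell(A)=\inf\Bigl\{\int_{\gamma^{-1}A}|\gamma'(t)|\,dt\colon\gamma\text{ is wide}\Bigr\}.$$

\begin{prop}\label{return}
For all large $n$ there is $c_n>0$ with the following property. For every standard path $\gamma$, every $\mu\in\mathcal M$ and every $\tau>0$, there is a finite family of closed intervals $J\subset[0,1]$ such that:
\begin{itemize}
\item[(a)] $f^q\gamma_J$ is standard and $|J|\le1/2$;
\item[(b)] $\gamma(J)\subset A_q(\mu,\tau+\varepsilon)$;
\item[(c)] $\sum|J|\ge e^{-\varepsilon n}\ell(A_n(\mu,\tau))$;
\item[(d)] the lengths and the mutual distances of the intervals are at least $c_n$.
\end{itemize}
\end{prop}
\begin{proof}
Let $E=\gamma^{-1}A_n(\mu,\tau)$. Since $|\gamma'|\le CQ$, we have $|E|\ge\ell(A_n(\mu,\tau))/(CQ)$. By Lemma \ref{double}, $w(f^n\gamma)>\rho$. So by continuity, each point of $E$ lies in a closed interval $H$ with
$$\max_{1\le k\le n}w(f^k\gamma_H)=\rho.$$
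These intervals satisfy $|H|\ge\rho/(CQL^n)$. Apply the Vitali covering lemma to the concentric intervals of triple length. We obtain a finite subfamily whose triples are disjoint and for which $\sum|H|\ge|E|/15$. Each $\gamma_H$ is $n$-thin, so Proposition \ref{thin} gives $\gamma(H)\subset A_q(\mu,\tau+\varepsilon)$ for large $n$. We now choose one interval $J$ in each $H$.

The path $\alpha=f^{n+N_0}\gamma_H$ is wide by Lemma \ref{double}, and $\|\alpha\|\le CQ^2$ by Lemma \ref{markov}. Apply Lemma \ref{double} $m$ times in succession. This gives $2^m\ge Q^8$ disjoint intervals $J_i\subset[0,1]$ such that each $f^M\alpha_{J_i}$ is wide. Any two of the sets $\alpha(J_i)$ are $d_0$ apart at some time up to $M$. So their mutual distances are at least $4\eta$, where $\eta=d_0L^{-M}/4$.

We count the $J_i$ that meet $\{|\alpha'|<\eta\}$. Divide $[0,1]$ into pieces of length at most $(\eta/\|\alpha\|^r)^{1/(r-1)}$. The number of pieces needed is at most
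$$1+\eta^{-1/(r-1)}\|\alpha\|^2\le CQ^6.$$
On each piece, $\alpha'$ is within $\eta$ of a polynomial map $P$ of degree at most $r-2$. Thus
$$\{|\alpha'|<\eta\}\subset\{|P|\le2\eta\}\subset\{|\alpha'|\le3\eta\}$$
on that piece. The middle set has at most $r$ components. The $\alpha$-image of each component has diameter at most $3\eta$, so each component meets at most one $J_i$. Hence at most $CQ^6$ of the $J_i$ meet $\{|\alpha'|<\eta\}$. At most $Q^3$ of them are longer than $Q^{-3}$. For large $n$ there is therefore a $J_i$ with $|J_i|\le Q^{-3}$ on which $|\alpha'|\ge\eta$.

Shrink this interval to an interval $J'$ with $\max_{1\le k\le M}w(f^k\alpha_{J'})=\rho$. Then
$$|J'|\ge\frac{\rho}{CQ^2L^M}\ge C^{-1}Q^{-2-8\Theta}.$$
The path $f^{M+N_0}\alpha_{J'}$ is wide and injective. Since $\|\alpha_{J'}\|=1$ and $\alpha_{J'}$ is $M$-thin, Lemma \ref{markov} gives $\|f^{M+N_0}\alpha_{J'}\|\le Ce^{\kappa M}\le Q$. The speed of this path is at least
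$$L^{-M-N_0}\eta|J'|\ge C^{-1}Q^{-2-24\Theta}\ge e^{-\varepsilon n}.$$
So it is standard.

Let $J\subset H$ be the interval corresponding to $J'$. Then $f^q\gamma_J=f^{M+N_0}\alpha_{J'}$ and $|J|=|H||J'|$. This gives (a), (b) and (d). Finally $\sum|J|\ge C^{-1}Q^{-3-8\Theta}\ell(A_n(\mu,\tau))$, which gives (c).
\end{proof}

The proposition can be iterated. Given a standard path $\gamma$ and measures $\mu_1,\mu_2,\ldots$, we obtain nested families $\mathcal J_1,\mathcal J_2,\ldots$ of subintervals of $[0,1]$. For $J\in\mathcal J_k$ the path $f^{kq}\gamma_J$ is standard, and
\begin{equation}\label{iterate}
f^{(i-1)q}\gamma(J)\subset A_q(\mu_i,\tau+\varepsilon)\quad(1\le i\le k),\qquad
\sum_{J\in\mathcal J_k}|J|\ge\prod_{i=1}^ke^{-\varepsilon n}\ell(A_n(\mu_i,\tau)).
\end{equation}

\section{Upper estimate of deviation probabilities}

The upper bound rests on the next statement.

\begin{prop}\label{upper}
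Let $B\subset\mathcal U$ be compact and $\varepsilon\in(0,1)$. For all large $n$ and every $\mu\in\mathcal M$ with $\Leb(B\cap A_n(\mu,\varepsilon))>0$, there is an ergodic $\nu\in\mathcal M_f$ such that $d(\nu,\mu)\le3\varepsilon$ and
$$\frac1n\log\Leb(B\cap A_n(\mu,\varepsilon))\le F(\nu)+3\varepsilon.$$
\end{prop}

We first deduce \eqref{up} for every compact $B\subset\mathcal U$. Let $t<\inf_{\mathcal K}I$. For each $\mu\in\mathcal K$ choose $\varepsilon$ so small that $F+3\varepsilon\le-t$ on the ball of radius $3\varepsilon$ about $\mu$. Then $\Leb(B\cap A_n(\mu,\varepsilon))\le e^{-tn}$ for large $n$. Finitely many of the corresponding $\varepsilon$-balls cover the compact set $\mathcal K$, and \eqref{up} follows.

The proof of the proposition has two parts. In Sect.\ref{tolength} we pass from area to length. In Sect.\ref{tomeasure} we pass from length to an invariant measure.

\subsection{From area to length}\label{tolength}

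\begin{lemma}\label{area}
Let $B\subset\mathcal U$ be compact and $\varepsilon>0$. For all large $n$ and all $\mu\in\mathcal M$,
$$\Leb(B\cap A_n(\mu,\varepsilon))\le e^{\varepsilon n}\ell(A_n(\mu,2\varepsilon)).$$
\end{lemma}
\begin{proof}
Write $B$ as a finite union of compact sets $B_i$, each of which has an iterate $f^{k_i}B_i$ inside a cell. Fix $i$, and put
$$A=f^{k_i}(B_i\cap A_n(\mu,\varepsilon)),\qquad\kappa=\varepsilon/3.$$
It suffices to prove $\Leb A\le Ce^{2\kappa n}\ell(A_n(\mu,2\varepsilon))$.

For $x\in A$ and a unit vector $\theta$, intersect $f^nD$ with the line through $f^nx$ in direction $\theta$. Let $\sigma(x,\theta)$ be the component containing $f^nx$. By integration in polar coordinates, the directions with $|\sigma(x,\theta)|\ge\rho$ have measure at most $C\Leb f^nD$, which tends to $0$. By Fubini's theorem we can fix $\theta$, depending on $n$ and $A$, so that
$$A'=\{x\in A\colon|\sigma(x,\theta)|<\rho\}$$
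has at least half the area of $A$. Let $\xi$ be a linear form of norm one with $\xi(\theta)=0$, and put $u=\xi\circ f^n$. Give each segment $\sigma=\sigma(x,\theta)$, $x\in A'$, the weight $m(\sigma)=\int_\sigma|\det Df^{-n}|\,ds$. Fubini's theorem on $f^nA'$ gives
\begin{equation}\label{fubini}
\Leb A'\le\int_{\mathbb R}\ \sum_{\sigma\subset\{\xi=c\}}m(\sigma)\,dc.
\end{equation}

Parametrize $\sigma$ affinely, and let $\beta=f^{-n}\sigma$. This path lies in $D$, passes through $A$, and ends on $\partial D$. It is $(n-N_0)$-thin, since otherwise Lemma \ref{double} would give $|\sigma|>\rho$. As $\|\sigma\|=1$, Lemma \ref{markov} yields $|\beta'|\le Ce^{\kappa n}$. In other words,
$$|Df^{-n}(y)\theta|\le Ce^{\kappa n}/|\sigma|\qquad\text{for all }y\in\sigma.$$
By Proposition \ref{thin}, $|\det Df^n|$ varies on $\beta$ by a factor of at most $e^{\kappa n}$. Cramer's rule in dimension two gives
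$$|\nabla u(z)|=|\det Df^n(z)|\cdot|Df^{-n}(f^nz)\theta|.$$
Combining these three facts, we obtain
\begin{equation}\label{weight}
m(\sigma)\le\frac{Ce^{2\kappa n}}{|\nabla u(z)|}\qquad\text{for \emph{every} }z\in\beta.
\end{equation}

Let $\gamma$ be any wide path. Take $N$ from Lemma \ref{cross} for $B'=f^{k_i}B_i$, and put $\gamma_1=f^N\gamma$ and $v=u\circ\gamma_1$. For large $n$, each $\beta$ contains a point $\gamma_1(t)$. By Proposition \ref{thin}, this $t$ belongs to $E=\gamma^{-1}A_n(\mu,2\varepsilon)$. Different segments on the line $\{\xi=c\}$ are disjoint, so they give different solutions of $v(t)=c$.

By Sard's theorem, almost every $c$ is a regular value of $v$. Also $|v'|\le|\nabla u\circ\gamma_1|\,|\gamma_1'|$. Hence \eqref{fubini}, \eqref{weight} and the change of variables $c=v(t)$ give
$$\Leb A'\le Ce^{2\kappa n}\int_{\mathbb R}\ \sum_{t\in E,\ v(t)=c}\frac{|\gamma_1'(t)|}{|v'(t)|}\,dc
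\le Ce^{2\kappa n}L^N\int_E|\gamma'(t)|\,dt.$$
Take the infimum over $\gamma$.
\end{proof}

\subsection{Construction of an invariant measure}\label{tomeasure}
We now prove Proposition \ref{upper}. Fix a large $n$, and put
$$Z=e^{-\varepsilon n}\ell(A_n(\mu,2\varepsilon)).$$
By Lemma \ref{area}, $Z>0$. Take a standard path $\gamma$, and use \eqref{iterate} with $\tau=2\varepsilon$ and all $\mu_i=\mu$. Let $K=\bigcap_k\bigcup_{J\in\mathcal J_k}J$. Every interval of every $\mathcal J_k$ meets $K$. Below, $O(1)$ may depend on $n$ but not on $k$.

Let $G=f^q$, and let $\hat G$ be the map induced by $DG$ on $D\times\mathbb P^1$. Put
$$\psi(x,[v])=\log\frac{|DG(x)v|}{|v|},\qquad\psi_k=\sum_{i<k}\psi\circ\hat G^i,\qquad\hat\gamma=(\gamma,[\gamma']).$$
The speeds of standard paths lie between $e^{-\varepsilon n}$ and $CQ$. Therefore
\begin{equation}\label{sum}
\psi_k(\hat\gamma(t))=-\log|J|+O(1)\qquad\text{for }t\in J\in\mathcal J_k.
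\end{equation}
Let $Y$ be the closure of the forward $\hat G$-orbit of $\hat\gamma(K)$. It projects into $A_q(\mu,3\varepsilon)$. By \eqref{sum} and Proposition \ref{return}(a),
\begin{equation}\label{expand}
\psi_k\ge k\log2-O(1)\quad\text{on }Y.
\end{equation}

We claim that the topological pressure of $-\psi$ for $\hat G|_Y$ is at least $\log Z$. Standard paths have speed bounded below and second derivative bounded above. So there is $a\in(0,1)$ such that every standard path $\tilde\gamma$ satisfies
$$|\tilde\gamma(s)-\tilde\gamma(t)|\ge a|s-t|\quad\text{whenever }|s-t|\le a.$$
Put $\zeta=ac_n/2$. Suppose that $s,t\in K$, $|s-t|\le\zeta$, and $|G^i\gamma(s)-G^i\gamma(t)|\le a\zeta$ for $0\le i\le k$. By Proposition \ref{return}(d), $s$ and $t$ lie in the same $J\in\mathcal J_1$, and their parameters on $\gamma_J$ differ by at most $a$. Since $G\gamma_J$ is standard, these parameters in fact differ by at most $\zeta$. By induction, $s$ and $t$ lie in the same interval of $\mathcal J_k$.

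Choose $t_J\in K\cap J$ for each $J\in\mathcal J_k$. By \eqref{iterate}, $\sum|J|\ge Z^k$. Hence some interval of length $\zeta$ contains points $t_J$ whose intervals $J$ have total length at least $\zeta Z^k/2$. The corresponding points $\hat\gamma(t_J)$ are $(k+1,a\zeta)$-separated. Together with \eqref{sum}, this proves the claim.

By the variational principle there is an ergodic measure $\hat\nu$ on $Y$ with
$$h(\hat G,\hat\nu)-\int\psi\,d\hat\nu\ge\log Z-1.$$
Let $\nu_0$ be its projection to $D$. The fiber maps are circle homeomorphisms and carry no entropy, so $h(G,\nu_0)=h(\hat G,\hat\nu)$ by \cite{LW}. By the theorems of Birkhoff and Oseledets, $\int\psi\,d\hat\nu$ is a Lyapunov exponent of $(G,\nu_0)$. It is positive by \eqref{expand}. The two exponents have negative sum, so it is the larger one.

The measure $\nu=\int\delta_x^q\,d\nu_0(x)$ is ergodic for $f$, and $d(\nu,\mu)\le3\varepsilon$. Using $F(\nu)\le0$, $q\ge n$ and Lemma \ref{area}, we get
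$$nF(\nu)\ge qF(\nu)\ge\log Z-1\ge\log\Leb(B\cap A_n(\mu,\varepsilon))-2\varepsilon n-1.$$
This proves Proposition \ref{upper}.\qed

\section{Lower estimate and proof of Theorem A}

We first show that every wide path sees every ergodic measure. We then use the returns of Sect.3 to combine several ergodic measures.

\subsection{Ergodic measures}

\begin{lemma}\label{ergodic}
If $\mu$ is ergodic and $\varepsilon>0$, then $\ell(A_n(\mu,\varepsilon))\ge e^{n(F(\mu)-\varepsilon)}$ for all large $n$.
\end{lemma}
\begin{proof}
Put $\kappa=\varepsilon/3$ and $B_k(x,\delta)=\{y\in D\colon|f^iy-f^ix|\le\delta\text{ for }0\le i<k\}$. There are $\delta>0$ and a set $P$ with $\mu(P)>1/2$ such that, for all large $n$ and all $x\in P$:
\begin{itemize}
\item[(i)] $B_n(x,2\delta)\subset A_n(\mu,\varepsilon/2)$;
\item[(ii)] $\mu(B_n(x,4\delta))\le e^{-n(h(\mu)-\kappa)}$;
\item[(iii)] $\|Df^k\|\le e^{n(\lambda(\mu)+\kappa)}$ on $B_k(x,2\delta)$, for all $k\le n$.
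\end{itemize}
Property (i) follows from Birkhoff's theorem, and (ii) from the Brin--Katok formula \cite{BK}. For (iii), choose $s$ such that $\phi=\frac1s\log\|Df^s\|$ has $\mu(\phi)<\lambda(\mu)+\kappa/2$. Subadditivity gives $\log\|Df^k\|\le S_k\phi+\mathrm{const}$. Now use Birkhoff's theorem, the continuity of $\phi$, and $\lambda(\mu)\ge0$.

By Lemma \ref{typical} and Proposition \ref{dense}, $W^u(p)$ straddles $W(x)$ for a.e.\ $x$. By Lemma \ref{incl}(b), for all $j$ larger than some $j(x)$, the $f^j$-image of every wide path meets $W(x)$. We may also require $\diam f^jW(x)\le\delta$ for all $j>j(x)$.

Let $P_j$ be the closed set of points $x$ with the following property: for every wide $\gamma$, the path $f^{2j}\gamma$ contains a point $y$ with $|f^iy-f^ix|\le\delta$ for all $i\ge0$. Then $P_j\supset f^j\{x\colon j(x)<j\}$, so $\mu(P_j)\to1$. Fix $j\ge N_0$ with $\mu(P\cap P_j)>1/4$.

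By (ii), $P\cap P_j$ contains an $(n,4\delta)$-separated set with at least $\frac14e^{n(h(\mu)-\kappa)}$ points. Let $\gamma$ be wide. For each point $x$ of this set, take a subpath of $f^{2j}\gamma$ through the corresponding $y$, of length $\delta e^{-n(\lambda(\mu)+\kappa)}$. By (iii) and induction on $k$, it lies in $B_n(x,2\delta)$. These subpaths are disjoint. By (i), their preimages in $\gamma$ lie in $A_n(\mu,\varepsilon)$ for large $n$. Hence
$$\ell(A_n(\mu,\varepsilon))\ge\tfrac14\delta L^{-2j}e^{n(F(\mu)-2\kappa)}.\qedhere$$
\end{proof}

\subsection{The lower bound}
Let $B$ be as in Theorem A. By \eqref{sdense}, its interior meets $W^s(p)$ in either case. Take a segment in $\inte B$ that crosses $W^s(p)$ transversally. One of its iterates straddles $W$. By Lemma \ref{incl}(b), its image under some $f^N$ has $w>\rho$. The same holds for all nearby parallel segments, which fill a rectangle in $B$. For any $\varepsilon$, the $f^N$-images of these segments are all standard once $n$ is large.

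Let $\mu\in\mathcal M_f$ and $\varepsilon\in(0,1)$. The value $F(\mu)$ is the average of $F$ over the ergodic decomposition of $\mu$. So there are ergodic measures $\mu_1,\ldots,\mu_j$ with
$$d\Bigl(\frac1j\sum_i\mu_i,\ \mu\Bigr)\le\varepsilon,\qquad\frac1j\sum_iF(\mu_i)\ge F(\mu)-\varepsilon.$$
Extend this sequence periodically. Fix $n$ large enough for Proposition \ref{return}, for Lemma \ref{ergodic} applied to each $\mu_i$, and for the above paths to be standard.

Apply \eqref{iterate} with $\tau=\varepsilon$ to each of these paths $\gamma$. For every $k$, the intervals of $\mathcal J_{kj}$ are mapped by $\gamma$ into $A_{kjq}(\mu,3\varepsilon)$. Their total length is at least
$$e^{kjn(F(\mu)-3\varepsilon)}\ge e^{kjq(F(\mu)-3\varepsilon)}.$$
The numbers $N$ and $jq$ are fixed. So Fubini's theorem gives
$$\varliminf_{T\to\infty}\frac1T\log\Leb(B\cap A_T(\mu,4\varepsilon))\ge F(\mu)-3\varepsilon.$$
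For an open set $\mathcal G$ we have $\sup_{\mathcal G}F=-\inf_{\mathcal G}I$, and \eqref{low} follows.

\subsection{The whole disc}
It remains to prove \eqref{local}. Sets $B$ as in Theorem A exist, because some cell meets $\Lambda$. So the lower estimate follows from \eqref{low}.

Let $\mu(\mathcal U)=1$ and $\tau>0$. Choose a compact set $B\subset\mathcal U$ whose interior in $D$ has $\mu$-measure greater than $1-\tau$. If $\varepsilon<\tau$ is small, every $x\in A_n(\mu,\varepsilon)$ has $\delta_x^n(B)>1-\tau$. So $f^kx\in B\cap A_n(\mu,2\tau)$ for some $k\le\tau n$. Therefore
$$\Leb A_n(\mu,\varepsilon)\le(\tau n+1)L^{2\tau n}\Leb(B\cap A_n(\mu,2\tau)).$$
Apply \eqref{up}, let $\tau\to0$, and use the lower semi-continuity of $I$. This completes the proof of Theorem A.\qed

\section{Benedicks--Carleson attractors}

In this section we prove Theorem B. The parameters of \cite{BC} have $a$ in a fixed compact subinterval of $(1.6,2)$, and $b>0$ small depending on that interval. We use the following known facts about them.
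\begin{itemize}
\item The set $\overline{W^u(p)}$ is the support of a mixing SRB measure \cite{BC,BY}.
\item Almost every point of the basin of $\overline{W^u(p)}$ is generic for this measure, and $W^s(p)$ is dense in the basin \cite{BV}.
\end{itemize}

In the coordinates $(x,u)=(x,y/b)$ the map is $f(x,u)=(1-ax^2+bu,\ x)$. Fix $s>1$ with $s<1/2+1/a$ and $1-as^2>-s$ throughout the parameter interval. Let $D=[-s,s]\times[-2,2]$. For small $b$ we have $fD\subset\inte D$. The first assertion of the next lemma is well known (cf.\ \cite{BS,BV}); the argument also gives the second.

\begin{lemma}\label{henon}
For small $b>0$, $\Lambda=\overline{W^u(p)}$ and $\mathcal U\supset D\setminus W^+$.
\end{lemma}

Given the lemma, $D$ lies in the basin of $\overline{W^u(p)}$, and the facts above give (A1) and (A2).

For small $b$, $D$ lies in the region of \cite[Theorem 2]{CP}. By that theorem, for every ergodic measure and almost every $x$, neither branch of $W^s(x)$ is contained in $\Lambda$. Let $X_k$ be the set of points at which both branches leave $f^kD$. The sets $X_k$ increase to a set of full measure, and $X_k=f^kX_0$. So $X_0$ has full measure, which is (A3).

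Theorem B now follows from Theorem A and the density of $W^s(p)$. For the last assertion, note that $\mu(W^+)=\mu(\{p\})$ if $\mu$ is invariant, and that all terms in \eqref{local} are $-\infty$ if it is not.

\begin{proof}[Proof of Lemma \ref{henon}]
Let $p_0$ be the positive fixed point of $x\mapsto1-ax^2$. Since $a>1.6$, we have $1-a<-p_0$. For small $\eta>0$, the inverse branch $\chi_0(x)=\sqrt{(1-x)/a}$ maps $J=[-p_0-\eta,1-\eta]$ into its interior, and its iterates converge uniformly to $p_0$ on $J$.

Compact pieces of the invariant manifolds of $p$ converge in the $C^1$ topology as $b\to0$. This gives the following picture for small $b$.
\begin{itemize}
\item The cut $W$ is close to the line $x=p_0$, and $f$ exchanges its two sides near $W$.
\item $W^u(p)$ contains the graph $U$ of a function $\chi$ close to $\chi_0$ on $J$, and
$$U\subset fU=\{(1-au^2+b\chi(u),\,u)\colon u\in J\}.$$
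\item The curve $fU$ crosses $W$ transversally at $p$ and at a point $z$ with $u$ close to $-p_0$.
\end{itemize}
The arcs from $p$ to $z$ in $fU$ and in $W$ bound a closed region $R$ to the right of $W$. Its interior is a cell. Put
$$E=\{(x,u)\in D\colon x\in J,\ u>\chi(x)\}.$$
We need two observations.

\smallskip
(i) \emph{Let $v=(x,u)\in D$. Suppose that $fv\in E$, or that $fv\notin R$ lies on or to the right of $W$. Then $v\in E$. In the first case $f$ multiplies the height above $U$ by $O(b)$.}

Indeed, in both cases $x\in J$ and $fv$ lies strictly to the right of $fU$. Its horizontal displacement from $fU$ is $b(u-\chi(x))$, and $b>0$. The last claim holds because $U\subset fU$ has bounded slope.

\smallskip
(ii) \emph{An orbit in $D$ stays strictly to the left of $W$ for only a bounded number of consecutive steps.}

Indeed, if $v$ and $fv$ are both on the left, then $|x|\ge p_0-O(b)$. The point $v$ is not near $W$, where the sides are exchanged. So $-s\le x\le-p_0+O(b)$, and there $f$ increases $x$ by a definite amount.

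\smallskip
By (i), a point of $\Lambda\cap E$ would have its whole backward orbit in $E$, with unbounded height. So $\Lambda\cap E=\emptyset$. By (i) and (ii), every point of $\Lambda$ lies in $f^nR$ for infinitely many $n$. The area of $f^nR$ tends to $0$, and its stable edge shrinks to $p$. Hence $\Lambda\subset\overline{W^u(p)}$. The opposite inclusion is clear.

Suppose a forward orbit $(x_k,u_k)$ stays in $E$. Then $x_k=\chi_0(x_{k+1})+O(b)$ for all $k$, so all $x_k$ are close to $p_0$, and the orbit starts on $W^+$. Together with (i), this shows that the orbit of any $v\in D\setminus W^+$ eventually stays outside $E$.

If $v\notin W^s(p)$, then by (i) and (ii) its orbit visits $R\setminus W$ infinitely often. It visits the compact unstable arc $fU$ only finitely often, so it enters the cell $\inte R$.

If $v\in W^s(p)$, its orbit enters the open arc of $W$ between $p$ and $z$. The homoclinic point $z$ is transverse and the unstable eigenvalue of $p$ is negative. By the inclination lemma, $W^s(p)$ contains cuts $C^1$-close to $W$ on both sides. Two of them, with two arcs of $fU$, bound a cell containing that open arc. So $v\in\mathcal U$ in both cases.
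\end{proof}

\end{document}
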